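\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{quest}{Question}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title{Subalgebras of rings of differential operators on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finitely generated domain of Gelfand-Kirillov dimension less than three over an algebraically closed field of characteristic $0$. We prove that if $A$ has a nonzero locally nilpotent derivation then $A$ is noetherian, which confirms a conjecture of Bell and Smoktunowicz. More generally, if $A$ has a nonzero locally finite derivation and satisfies no polynomial identity, then $A$ is noetherian, has quadratic growth, and embeds birationally in the ring of differential operators on a curve, a quantum torus, or a twisted homogeneous coordinate ring of an elliptic curve. The main step is to show that every finitely generated algebra of differential operators on a curve is noetherian. For the Weyl algebra this answers a question of Rogalski, Sierra and Stafford.
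\end{abstract}
\maketitle

\section{Introduction}
Throughout, $k$ is an algebraically closed field of characteristic $0$, and \emph{noetherian} means left and right noetherian. A $k$-linear derivation $\delta$ of a $k$-algebra $A$ is \emph{locally finite} if every element of $A$ lies in a finite-dimensional $\delta$-stable subspace. It is \emph{locally nilpotent} if every element is killed by a power of $\delta$. Locally nilpotent derivations correspond to actions of the additive group, while locally finite derivations also account for actions of the multiplicative group, that is, for $\mathbb Z$-gradings.

Let $V$ be a finite-dimensional generating subspace of $A$ containing $1$. The \emph{Gelfand-Kirillov dimension} (GK dimension) of $A$ is $\limsup_n \log(\dim V^n)/\log n$, and $A$ has \emph{quadratic growth} if $\dim V^n$ lies between two positive multiples of $n^2$. A domain $A$ of finite GK dimension has a quotient division ring $Q(A)$; see \cite{KL}. Domains of GK dimension two play the role of noncommutative affine surfaces, and Artin \cite{Ar} has proposed a list of the division rings attached to noncommutative surfaces.

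Bell and Smoktunowicz \cite{BS} studied finitely generated domains $A$ of GK dimension less than three that have a nonzero locally nilpotent derivation. They proved that either $A$ satisfies a polynomial identity or $A\subseteq\mathcal D(X)\subseteq Q(A)$, where $\mathcal D(X)$ is the ring of differential operators on a smooth affine curve $X$. In the second case $A$ has quadratic growth, and they conjectured that it is noetherian \cite[Conjecture 4.2]{BS}.

Our first result proves this conjecture and extends the classification to all locally finite derivations. Two more families then appear. One consists of the quantum tori $\mathcal T_q=k\langle x^{\pm1},y^{\pm1}\rangle/(yx-qxy)$, and the other of the twisted homogeneous coordinate rings $B(E,\mathcal L,\sigma)$ of elliptic curves.

\begin{thm}\label{thm: class}
Let $A$ be a finitely generated $k$-algebra that is a domain of GK dimension less than three, and let $\delta$ be a nonzero locally finite derivation of $A$. Then either $A$ satisfies a polynomial identity, or $A$ is noetherian, finitely presented and of quadratic growth, and $A\subseteq B\subseteq Q(A)$ for an algebra $B$ isomorphic to one of the following:
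\begin{enumerate}
\item $\mathcal D(X)$, where $X$ is a smooth irreducible affine curve;
\item $\mathcal T_q$, where $q\in k^*$ is not a root of unity;
\item $B(E,\mathcal L,\sigma)$, where $E$ is an elliptic curve and $\sigma$ has infinite order.
\end{enumerate}
If $\delta$ is locally nilpotent, then either $A$ is commutative or case {\rm(1)} holds, and so $A$ is always noetherian.
\end{thm}

The noetherian property comes from a result in which no derivation is assumed.

\begin{thm}\label{thm: noeth}
Let $B$ be either the ring of differential operators on an irreducible affine curve over $k$, or $\mathcal T_q$ with $q$ not a root of unity. Then every finitely generated subalgebra of $B$ is noetherian and finitely presented.
\end{thm}

Finite generation is needed here, since the Weyl algebra $A_1=\mathcal D(\mathbb A^1)$ has non-noetherian subalgebras \cite{Ba}. Rogalski, Sierra and Stafford \cite[\S3]{RSS} asked whether $A_1$, or the Jordan plane $k\langle x,x^2\partial\rangle\subseteq A_1$, has one that is finitely generated. Theorem \ref{thm: noeth} shows that neither does.

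The closest earlier results are the following. Smith and Stafford \cite{SS} proved that $\mathcal D(X)$ itself is noetherian, even when $X$ is singular. Artin and Stafford \cite{AS} described the finitely generated connected graded domains of GK dimension two, and showed that these are noetherian when the associated automorphism has infinite order. Building on this, Rogalski, Sierra and Stafford \cite[Theorem 1.1]{RSS} proved that every subalgebra of a ring in case (3) is noetherian. Bell \cite{Be2} proved that finitely generated simple Goldie algebras of quadratic growth are noetherian, and Bell and Rogalski \cite{BR} classified the simple $\mathbb Z$-graded domains of GK dimension two.

The difficulty in Theorem \ref{thm: noeth} is that the associated graded ring for the order filtration need not be noetherian. For the finitely generated algebra $k+xA_1$, for example, it is $k+xk[x,\xi]$. We use instead a filtration that depends on the generators. It is defined by finitely many valuations read off from their Newton polygons, in the manner of the Rees valuations of an ideal in commutative algebra.

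In \S2 we give two criteria for a graded algebra to be noetherian. We prove Theorem \ref{thm: noeth} in \S3 and Theorem \ref{thm: class} in \S4. In \S5 we show that Theorem \ref{thm: class} fails in GK dimension three and over $\mathbb R$, and that its polynomial identity alternative is needed.

\section{Graded algebras of quadratic growth}
Let $K$ be the function field of a smooth projective curve $X$, and let $v_p$ be the valuation at $p\in X$. For a nonzero subspace $W\subseteq K$, let $v_p(W)$ be the infimum of $v_p$ on $W$. If $W$ is finite-dimensional, put $D(W)=-\sum_p v_p(W)\,p$. This is the least divisor $D$ with $W\subseteq H^0(D)$, and it has nonnegative degree. We call $W$ \emph{complete} if $W=H^0(D(W))$. Note that $D(UW)=D(U)+D(W)$.

Given a $k$-automorphism $\sigma$ of $K$, we let $\tau$ be the automorphism of $X$ with $v_{\tau p}(\sigma f)=v_p(f)$. In $K[z^{\pm1};\sigma]$ we have $zf=\sigma(f)z$. We write a graded subalgebra as $S=\bigoplus S_nz^n$ with $S_n\subseteq K$, so that $S_m\sigma^m(S_n)\subseteq S_{m+n}$.

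The first criterion is commutative, and is standard.

\begin{lem}\label{lem: comm}
Let $S$ be a graded subalgebra of $K[z]$, let $m\ge1$, and let $W$ be a nonzero finite-dimensional subspace of $S_m$. Suppose that $v_p(f)\ge (j/m)v_p(W)$ for all $p\in X$, $j\ge 0$ and $f\in S_j$. Then $S$ is noetherian.
\end{lem}
\begin{proof}
Put $D=D(W)$. Since $W$ generates $\mathcal O(D)$, it defines a morphism $\pi$ from $X$ to $\operatorname{Proj}\operatorname{Sym}W$. For $0\le i<m$, Serre's finiteness theorem applied to $\pi_*\mathcal O(\lfloor iD/m\rfloor)$ shows that $\bigoplus_{n\ge0}H^0(\lfloor iD/m\rfloor+nD)$ is a finite module over $\operatorname{Sym}W$. As $S_j\subseteq H^0(\lfloor jD/m\rfloor)$, the ring $S$ is a finite module over $k[Wz^m]$.
\end{proof}

For the rest of this section $X=\mathbb P^1$.

\begin{lem}\label{lem: complete}
Let $U$, $U'$ and $W$ be nonzero finite-dimensional subspaces of $K$, with $U$ and $U'$ complete.
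\begin{enumerate}
\item If $U\cap U'\ne0$, then $U+U'$ is complete.
\item If $\deg D(U)\ge\deg D(W)$, then $UW$ is complete.
\end{enumerate}
\end{lem}
\begin{proof}
Recall that $\dim H^0(D)=\deg D+1$ when $\deg D\ge0$. In (1), write $D=D(U)$ and $D'=D(U')$. Then $U\cap U'=H^0(\min(D,D'))$ is nonzero, so
$$\dim(U+U')=\deg D+\deg D'-\deg\min(D,D')+1=\deg\max(D,D')+1,$$
as required. In (2), the spaces $wU$ with $0\neq w\in W$ are complete of dimension $\deg D(U)+1$. They lie in $H^0(D(U)+D(W))$, which has dimension at most $2\deg D(U)+1$. So any two of them meet nontrivially, and we apply (1) repeatedly.
\end{proof}

Now suppose that $\sigma$ has infinite order. We can write $K=k(u)$, where either $\sigma(u)=u+1$, or $\sigma(u)=qu$ with $q$ not a root of unity. The set $\Omega$ of fixed points of $\tau$ is $\{\infty\}$ or $\{0,\infty\}$, and all other orbits are infinite. Let $R$ be the ring of functions regular outside $\Omega$, so $R=k[u]$ or $R=k[u^{\pm1}]$. On each infinite orbit we choose a point $p_0$ and put $p_i=\tau^ip_0$.

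For finitely generated $S$, the next result is contained in the work of Artin and Stafford \cite[Theorem 5.6]{AS}. The algebras we shall meet are not known in advance to be finitely generated, so we give a direct proof. Its second step is modelled on the study of sequences of divisors in \cite{AS}.

\begin{prop}\label{prop: twisted}
Let $S$ be a graded subalgebra of $R[z;\sigma]$. Suppose that for each $\omega\in\Omega$ there is $\rho_\omega\in\mathbb Q$ such that $v_\omega(f)\ge\rho_\omega n$ for all $n\ge 0$ and $f\in S_n$, with equality for some $n>0$ and some $f\in S_n$. Then $S$ is noetherian.
\end{prop}
\begin{proof}
The hypotheses are preserved by the anti-isomorphism $fz^n\mapsto z^nf$ from $R[z;\sigma]$ to $R[z;\sigma^{-1}]$. As $S$ is $\mathbb N$-graded, it therefore suffices to show that every nonzero graded right ideal is finitely generated. Note that $\dim S_n=O(n)$. Note also that replacing $z$ by $hz$, with $h\in K^*$, preserves the hypothesis at $\omega$, since it only changes $\rho_\omega$ to $\rho_\omega-v_\omega(h)$.

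\smallskip
\emph{Step 1: we may assume that $S$ has graded quotient ring $K[z^{\pm1};\sigma]$.}
Since $S$ is a domain of finite GK dimension, it has a graded quotient ring $K'[w^{\pm1};\sigma^d]$, where $K'\subseteq K$ and $w=gz^d$ with $d>0$ and $g\in K^*$. If $K'=k$, then $S\subseteq k[w]$ and we are done. Otherwise, replace $z$ and $\sigma$ by $z^d$ and $\sigma^d$, so that $d=1$.

The field $K'$ is rational by L\"uroth's theorem, and $\sigma|_{K'}$ has infinite order because $[K:K']$ is finite. Define $\Omega'$ and $R'$ for $K'$ as above. The covering of curves given by $K'\subseteq K$ is equivariant and has finite fibres, so $\Omega$ is the preimage of $\Omega'$ and $R'=R\cap K'$. Choose $0\ne b\in R'$ with $bg^{-1}\in R$, and put $z'=b^{-1}w$. Then $z\in Rz'$, and so
$$S\subseteq R[z';\sigma]\cap K'[z';\sigma]=R'[z';\sigma].$$
The hypotheses hold for this inclusion, which completes the reduction. In particular, $S_n\ne0$ for $n\gg0$.

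\smallskip
\emph{Step 2: after replacing $z$ by a suitable $hz$, there are $\ell,\ell'\in K^*$ with}
\begin{equation}\label{eq: zeros}
RS_n=R\,\ell\,\sigma^n(\ell')\qquad\text{for } n\gg0.
\end{equation}
Choose $n_0\ge 1$ with $S_n\ne0$ for all $n\ge n_0$, and choose nonzero $s_m\in S_m$ for $n_0\le m<2n_0$. Every $n\ge n_0$ is a sum of such integers $m$. Outside $\Omega$, the zeros of the $s_m$ lie on finitely many orbits, at points $p_i$ with $|i|\le c$, say. Taking products of the $s_mz^m$ shows that $v_p(S_n)=0$ on all the other infinite orbits when $n\ge n_0$.

On each of the finitely many remaining orbits, put
$$d(i,j)=v_{p_i}(S_{i+j})\in\mathbb N\qquad(i+j\ge n_0).$$
The same products show that $d(i,j)=0$ if $i<-c$ or $j<-c$. Multiplying by them on the right and on the left gives, for every $m\ge n_0$,
$$d(i,j+m)\le d(i,j)\ \text{ if } j>c,\qquad d(i+m,j)\le d(i,j)\ \text{ if } i>c.$$
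Hence $d(i,j)$ is eventually constant in each variable when the other is fixed. Moreover, if $\mu$ is the least value of $d(i,j)$ with $i,j>c$, then there is $c'>c$ such that $d(i,j)=\mu$ whenever $i,j>c'$.

Take $h\in R$ whose divisor outside $\Omega$ is the sum of the $\mu p_0$ over these orbits. Replacing $z$ by $hz$ subtracts $\mu$ from $d(i,j)$ when $i\ge0$ and $j\ge1$, and leaves the other values unchanged. After this change, and for $i+j$ large, $d(i,j)$ depends only on $i$ if $|i|\le c'$, depends only on $j$ if $|j|\le c'$, and is zero otherwise. This gives \eqref{eq: zeros}. From now on we do not use the inclusion $S\subseteq R[z;\sigma]$.

\smallskip
\emph{Step 3: nonzero graded right ideals contain large complete spaces.}
Put $\gamma=\ell\ell'$. By \eqref{eq: zeros} and $S_m\sigma^m(S_n)\subseteq S_{m+n}$, we have $\gamma\in R$. Choose $e$ so large and divisible that:
\begin{itemize}
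\item \eqref{eq: zeros} holds for all $n\ge e$;
\item $R\gamma+R\sigma^e(\gamma)=R$;
\item some $f_0\in S_e$ has $v_\omega(f_0)=\rho_\omega e$ for every $\omega\in\Omega$.
\end{itemize}
For the last condition, take a general linear combination of powers of the elements attaining the equalities in the hypothesis.

Define $T_n\subseteq S_n$ by $T_n=S_n$ for $e\le n<3e$, and
$$T_n=T_{n-e}\,\sigma^{n-e}(S_e)+T_{n-2e}\,\sigma^{n-2e}(S_{2e})\qquad(n\ge3e).$$
Then $RT_n=R\ell\sigma^n(\ell')$ by induction, because the two summands generate the multiples of this module by the coprime elements $\sigma^{n-e}(\gamma)$ and $\sigma^{n-2e}(\gamma)$. Also $v_\omega(T_n)-\rho_\omega n$ is bounded above, since $T_{n-e}\sigma^{n-e}(f_0)\subseteq T_n$.

Let $I=\bigoplus I_nz^n$ be a nonzero graded right ideal, and let $N$ be the maximum of $\deg D(S_n)$ for $e\le n<3e$. By Step 1, there is a nonzero homogeneous $s\in S$ with $u^is\in S$ for $0\le i\le N$. Multiplying on the left by a nonzero homogeneous element of $I$, we obtain a complete space $U\subseteq I_a$, for some $a$, with $\deg D(U)=N$.

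We claim that $U\sigma^a(T_n)$ is complete for all $n\ge e$. For $n<3e$ this is Lemma \ref{lem: complete}(2). For $n\ge3e$, the recursion expresses $U\sigma^a(T_n)$ as a sum of two spaces, each complete by induction and Lemma \ref{lem: complete}(2). Both contain the nonzero space
$$U\sigma^a\bigl(T_{n-2e}\,\sigma^{n-2e}(S_e)\,\sigma^{n-e}(S_e)\bigr),$$
so Lemma \ref{lem: complete}(1) proves the claim.

Let $J=Uz^aS$, a finitely generated right ideal contained in $I$, and write $RU\sigma^a(\ell)=R\ell_1$. By the claim, there is a constant $C\ge0$ such that, for $n\ge a+e$, the space
$$M_n=\{f\in R\ell_1\sigma^n(\ell'):\ v_\omega(f)\ge\rho_\omega n+C\text{ for all }\omega\in\Omega\}$$
satisfies $M_nz^n\subseteq J$. Also $R\ell_1\subseteq R\ell$, since $U\sigma^a(T_{n-a})\subseteq S_n$.

\smallskip
\emph{Step 4: $S/J$ is noetherian.}
By \eqref{eq: zeros} and the hypothesis at $\Omega$, the dimensions of the spaces $S_n/M_n$ are bounded. We claim that for $n\gg0$,
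$$f\in S_n\ \text{ and }\ f\sigma^n(f_0)\in M_{n+e}\quad\Longrightarrow\quad f\in M_n.$$
At a point of $\Omega$, the required inequality follows from the choice of $f_0$. At a point $p\notin\Omega$ with $v_p(\ell_1)=v_p(\ell)$, it holds for every $f\in S_n$. At each of the finitely many other points, $\sigma^n(f_0)$, $\sigma^n(\ell')$ and $\sigma^{n+e}(\ell')$ are units when $n\gg0$, so the inequality passes from $f\sigma^n(f_0)$ to $f$.

It follows that, for $n\gg0$,
$$\dim S_{n+e}/M_{n+e}\ \ge\ \dim\bigl(S_n\sigma^n(f_0)+M_{n+e}\bigr)/M_{n+e}\ \ge\ \dim S_n/M_n.$$
By boundedness these are eventually equalities, and so $S_{n+e}=S_n\sigma^n(f_0)+M_{n+e}$ for $n\gg0$. Thus $S/J$ is a finitely generated right module over $k[f_0z^e]$. Hence $I/J$ is finitely generated, and therefore so is $I$.
\end{proof}

\section{Finitely generated subalgebras}
In this section we prove Theorem \ref{thm: noeth}. A \emph{degree function} on an algebra $A$ is a map $\nu:A\setminus\{0\}\to\frac1N\mathbb Z$, for some $N$, that vanishes on $k^*$ and satisfies
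$$\nu(ab)=\nu(a)+\nu(b),\qquad \nu(a+b)\le\max(\nu(a),\nu(b)).$$
We set $\nu(0)=-\infty$. Each nonzero element has a \emph{leading form} in the associated graded ring $\gr_\nu A$.

\begin{lem}\label{lem: filt}
Let $\nu_1,\dots,\nu_s$ be degree functions on $A$, and put $\wt(a)=\max_j\nu_j(a)$. Suppose that $\wt(a)>0$ for all $a\in A\setminus k$. Let $S(\nu_j)\subseteq\gr_{\nu_j}A$ be the span of the leading forms of those $a\neq 0$ with $\nu_j(a)=\wt(a)$. Then each $S(\nu_j)$ is a graded subalgebra. If they are all noetherian, then $A$ is noetherian and finitely presented.
\end{lem}
\begin{proof}
After rescaling, $\wt$ defines an $\mathbb N$-filtration of $A$ whose associated graded ring $G$ is connected. There are natural ring homomorphisms $G\to\gr_{\nu_j}A$ with images $S(\nu_j)$, and their kernels have zero intersection. So $G$ embeds, as a module on either side, in the noetherian $G$-module $\prod_jS(\nu_j)$. Thus $G$ is noetherian, and being connected graded it is also finitely presented. Both properties lift from $G$ to $A$.
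\end{proof}

Our degree functions come from the classical Newton polygon of a formal differential operator. Let $F=k((t^{1/e}))$, with valuation $v$ normalized by $v(t)=1$, and let $\theta=t\,d/dt$. Given $c\in F$, write a nonzero operator $a\in F[\theta]$ as $a=\sum_if_i(\theta-c)^i$ with $f_i\in F$. For real $r\ge0$, put
$$\nu_{c,r}(a)=\max_i\,\bigl(ri-v(f_i)\bigr).$$
The \emph{leading polynomial} of $a$ at $(c,r)$ is $\bar a(y)=\sum_i\alpha_iy^i$, where $\alpha_i$ is the coefficient of $t^{ri-\nu_{c,r}(a)}$ in $f_i$. Neither of these changes if $e$ is replaced by a multiple.

\begin{lem}\label{lem: gauss}
Let $r\in\frac1e\mathbb N$.
\begin{enumerate}
\item The map $\nu_{c,r}$ is a degree function on $F[\theta]$. Let $z$ and $y$ be the leading forms of $t^{-1/e}$ and $t^r(\theta-c)$. The associated graded ring is $k[y][z^{\pm1}]$ if $r>0$, and is the skew Laurent ring with $zy=(y+1/e)z$ if $r=0$. The leading form of $a$ is $z^{e\nu_{c,r}(a)}\bar a(y)$.
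\item The function $r'\mapsto\nu_{c,r'}(a)$ is convex and piecewise linear, with slope $\ord(a)$ for $r'\gg0$. Its right derivative at $r$ is $\deg\bar a$. If $r>0$, its left derivative at $r$ is the multiplicity of $0$ as a root of $\bar a$.
\item Suppose that $r>0$, that $c'\in F$, and that the leading polynomial of $\theta-c'$ at $(c,r)$ has a root $\alpha$. Then $\nu_{c',r}=\nu_{c,r}$, and the leading polynomial of $a$ at $(c',r)$ is $\bar a(y+\alpha)$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $(\theta-c)^if=\sum_j\binom ij\theta^j(f)(\theta-c)^{i-j}$ and $v(\theta(f))\ge v(f)$. So $\nu_{c,r}$ defines a ring filtration, and the terms with $j>0$ do not contribute to the associated graded ring when $r>0$. When $r=0$, the stated relation comes from $[\theta,t^\lambda]=\lambda t^\lambda$. In both cases the graded ring is a domain, which gives (1).

Part (2) holds because the exponents occurring in $\bar a$ are exactly the indices that attain the maximum defining $\nu_{c,r}(a)$.

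In (3), the existence of a root means that $v(c'-c)\ge-r$, and then $\alpha$ is the constant term of $t^r(c'-c)$. Thus $\nu_{c,r}(\theta-c')\le r$, which gives $\nu_{c,r}\le\nu_{c',r}$. Equality follows by symmetry. Finally, the leading form of $t^r(\theta-c')$ is $y-\alpha$.
\end{proof}

We also need the formal factorization theorem \cite[Chapter 3]{PS}: every nonzero element of $k((t))[\theta]$ can be written as $f(\theta-c_1)\cdots(\theta-c_j)$ with $f,c_1,\dots,c_j\in k((t^{1/e}))$, for some $e$.

\begin{prop}\label{prop: diff}
Let $K$ be the function field of a smooth projective curve $X$, and let $\partial$ be a nonzero derivation of $K$. Then every finitely generated subalgebra $A$ of the ring of differential operators $K[\partial]$ is noetherian and finitely presented.
\end{prop}
\begin{proof}
Let $a_1=1,a_2,\dots,a_s$ be nonzero generators of $A$, and let $m$ be the largest of their orders. If $m=0$ then $A$ is commutative, so assume that $m\ge1$. Choose a finite set $Z\subseteq X$ such that, for $p\notin Z$, the derivation $\partial$ preserves the local ring $\mathcal O_p$, and each $a_i$ lies in $\mathcal O_p[\partial]$ and has a unit as its leading coefficient. Then $A\subseteq\mathcal O_p[\partial]$ for $p\notin Z$.

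\smallskip
\emph{The filtration.} For $p\in Z$, a local parameter $t$ at $p$ gives an embedding $K[\partial]\subseteq k((t))[\theta]$, with $\partial=h\theta$ for some $h\in k((t))^*$. Fix a factorization of each $a_i$ into linear factors, and let $C_p$ be the finite nonempty set of all $c$ such that $\theta-c$ is one of the factors. We regard the sets $C_p$ as disjoint. For $c\in C_p$ and $r\ge0$, put
$$\phi_c(r)=\max_i\nu_{c,r}(a_i).$$
This function is nonnegative because $a_1=1$. It is piecewise linear with finitely many breakpoints, all rational, and it has slope $m$ for $r\gg0$. Call $r$ a \emph{vertex} of $\phi_c$ if $r=0$ or $r$ is a breakpoint. Enlarge $e$ so that all the elements $c$ lie in $k((t^{1/e}))$ and all the vertices lie in $\frac1e\mathbb N$.

We apply Lemma \ref{lem: filt} to the finite set of degree functions consisting of $\ord/m$ and of
$$\nu_{c,r}/\phi_c(r)\qquad(p\in Z,\ c\in C_p,\ r\text{ a vertex of }\phi_c\text{ with }\phi_c(r)>0).$$
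Their maximum $\wt$ is nonnegative on $A\setminus\{0\}$, and $\wt(a_i)\le1$ for all $i$. The key observation is that, for $0\ne a\in A$,
\begin{equation}\label{eq: key}
\nu_{c,r}(a)\le\wt(a)\,\phi_c(r)\qquad\text{for all }p\in Z,\ c\in C_p\text{ and }r\ge0.
\end{equation}
At a vertex with $\phi_c(r)>0$, this is the definition of $\wt$. At a vertex with $\phi_c(r)=0$, the degree function $\nu_{c,r}$ is nonpositive on the generators, and hence on all of $A$. Between consecutive vertices, $\nu_{c,r}(a)-\wt(a)\phi_c(r)$ is a convex function of $r$, so it remains nonpositive. Beyond the last vertex it is convex with eventual slope $\ord(a)-m\wt(a)\le0$, so it is nonincreasing. This proves \eqref{eq: key}.

If $\wt(a)=0$, then $a\in K$, and $a$ has no poles on $Z$ by \eqref{eq: key}. It has no poles elsewhere, so $a\in k$. It remains to check that the algebras $S(\nu)$ are noetherian. There are three cases.

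\smallskip
\emph{Case 1: $\nu=\ord/m$.} Here $S(\nu)\subseteq K[z]$, where $z$ is the symbol of $\partial$. Let $W$ be the span of the leading coefficients of the generators of order $m$. These generators have weight $1$, so $Wz^m\subseteq S(\nu)$.

Let $a\in A$ have order $j$, leading coefficient $f$, and weight $j/m$. For $p\notin Z$, we have $v_p(f)\ge0=v_p(W)$. For $p\in Z$, $c\in C_p$ and $r\gg0$, we have
$$\nu_{c,r}(a)=jr-v_p(f)-jv(h),\qquad\phi_c(r)=mr-v_p(W)-mv(h).$$
So \eqref{eq: key} gives $v_p(f)\ge(j/m)v_p(W)$. By Lemma \ref{lem: comm}, $S(\nu)$ is noetherian.

\smallskip
In the other two cases $\nu=\nu_{c,r}/\phi_c(r)$, with $c\in C_p$. Let $W\subseteq k[y]$ be the span of the leading polynomials $\bar a_i$ of those generators with $\nu_{c,r}(a_i)=\phi_c(r)$. These generators have weight $1$, so $z^{e\phi_c(r)}W\subseteq S(\nu)$.

Let $a\in A$ satisfy $\nu(a)=\wt(a)=n$, so that its leading form is $z^{ne\phi_c(r)}\bar a(y)$. Then \eqref{eq: key} is an equality at $(c,r)$. By Lemma \ref{lem: gauss}(2), the right derivative of $\phi_c$ at $r$ is $-v_\infty(W)$. Comparing right derivatives in \eqref{eq: key} therefore gives
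\begin{equation}\label{eq: infty}
v_\infty(\bar a)\ge n\,v_\infty(W).
\end{equation}

\emph{Case 2: $r=0$.} Put $u=ey$. Then $S(\nu)\subseteq k[u][z;\sigma]$ with $\sigma(u)=u+1$, and moving a power of $z$ past a polynomial does not change its degree. By \eqref{eq: infty}, the hypothesis of Proposition \ref{prop: twisted} holds with $\rho_\infty=v_\infty(W)/(e\phi_c(0))$, equality being attained by a generator. So $S(\nu)$ is noetherian.

\smallskip
\emph{Case 3: $r>0$.} Now $S(\nu)\subseteq k[y][z]$ is commutative. We claim that
\begin{equation}\label{eq: finite}
v_\alpha(\bar a)\ge n\,v_\alpha(W)\qquad\text{for all }\alpha\in k.
\end{equation}
This is clear if $v_\alpha(W)=0$. Otherwise $\alpha$ is a root of some $\bar a_i$. Leading polynomials are multiplicative, so $\alpha$ is a root of the leading polynomial of $\theta-c'$ for some $c'\in C_p$. By Lemma \ref{lem: gauss}(3), we have $\nu_{c',r}=\nu_{c,r}$, so \eqref{eq: key} is also an equality at $(c',r)$. By Lemma \ref{lem: gauss}(2) and (3), the left derivatives at $r$ of $\nu_{c',r}(a)$ and $\phi_{c'}(r)$ are $v_\alpha(\bar a)$ and $v_\alpha(W)$. Comparing left derivatives in \eqref{eq: key} gives \eqref{eq: finite}.

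By \eqref{eq: infty} and \eqref{eq: finite}, Lemma \ref{lem: comm} applies with the field $k(y)$, and $S(\nu)$ is noetherian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: noeth}]
The ring of differential operators on an irreducible affine curve with function field $K$ is contained in $K[\partial]$, so this case follows from Proposition \ref{prop: diff}.

Let $A\subseteq\mathcal T_q$ be generated by a finite set containing $1$. Let $\Delta\subseteq\mathbb R^2$ be the convex hull of the exponents of the monomials occurring in the generators, so that $0\in\Delta$. If $\Delta$ lies in a line, then $A$ is commutative. Otherwise $\Delta$ is defined by inequalities $\lambda_j\le\phi_j$, one for each edge, where $\lambda_j:\mathbb Z^2\to\mathbb Z$ is a surjective linear map and $\phi_j\in\mathbb N$.

Taking the maximum of $\lambda_j$ over the exponents of an element gives a degree function, which we also call $\lambda_j$. If $\phi_j=0$, it is nonpositive on $A$. We apply Lemma \ref{lem: filt} to the functions $\lambda_j/\phi_j$ with $\phi_j>0$. For $a\in A$ and $n\ge0$, we have $\wt(a)\le n$ if and only if the exponents of $a$ lie in $n\Delta$. In particular, $\wt(a)>0$ for $a\notin k$.

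Fix $j$ with $\phi_j>0$. Choose monomials $u$ and $z$ whose exponents form a basis of $\mathbb Z^2$, with $\lambda_j(u)=0$ and $\lambda_j(z)=1$. Then $zu=q^{\pm1}uz$. The $j$th edge of $\Delta$ joins the exponents of $u^\alpha z^{\phi_j}$ and $u^\beta z^{\phi_j}$ for some $\alpha<\beta$. If $\lambda_j(a)/\phi_j=\wt(a)=n$, then the leading form of $a$ is $f(u)z^{n\phi_j}$, where $v_0(f)\ge n\alpha$ and $v_\infty(f)\ge-n\beta$. Each of these bounds is attained by a generator of weight $1$. So $S(\lambda_j/\phi_j)$ is noetherian by Proposition \ref{prop: twisted}, and the theorem follows.
\end{proof}

\section{Classification theorem}
In this section we prove Theorem \ref{thm: class}. Throughout, $A$ is a finitely generated domain of GK dimension less than three. As in \cite{BS}, we rely on the following result.

\begin{thm}[Bell {\cite[Theorems 1.3 and 1.4]{Be1}}]\label{thm: bell}
Let $L$ be a division subalgebra of $Q(A)$ such that $Q(A)$ is infinite-dimensional as a left $L$-vector space. Then $L$ is a field of transcendence degree at most one over $k$.
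\end{thm}

The next proposition is the main theorem of \cite{BS}, with ``satisfies a polynomial identity'' sharpened to ``is commutative''. The proof follows their method.

\begin{prop}\label{prop: lnd}
If $A$ has a nonzero locally nilpotent derivation $\delta$, then either $A$ is commutative or $A\subseteq\mathcal D(X)\subseteq Q(A)$ for a smooth irreducible affine curve $X$.
\end{prop}
\begin{proof}
Extend $\delta$ to $Q(A)$, and let $L$ be its kernel, which is a division subalgebra. Choose $a\in A$ with $\delta(a)\ne0=\delta^2(a)$, and put $b=\delta(a)^{-1}a$. Then $\delta(b)=1$, so $\mu=[b,\,\cdot\,]$ preserves $L$. Since $\delta(fb^i)=ifb^{i-1}$ for $f\in L$, induction shows that $\ker\delta^{n+1}=\bigoplus_{i\le n}Lb^i$. Thus $A\subseteq L[b;\mu]\subseteq Q(A)$, and $L$ is a field of transcendence degree at most one by Theorem \ref{thm: bell}.

If $\mu$ vanishes on $L$, then $A$ is commutative. Otherwise choose $x\in L$ with $\mu(x)\ne0$. Let $K\subseteq L$ be the field generated by $x$, $\mu(x)$ and the coefficients of a finite set of generators of $A$. Then $K$ is finite and separable over $k(x)$, so $\mu(K)\subseteq K$. Choose a smooth affine curve $X$ with function field $K$ on which these coefficients are regular and $\mu$ is a nowhere vanishing vector field. Then $A\subseteq k[X][b;\mu]=\mathcal D(X)$.
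\end{proof}

We turn to gradings. Results close to the next lemma appear in \cite{AS} for connected graded algebras and in \cite{BR} for $\mathbb Z$-graded algebras of GK dimension two.

\begin{lem}\label{lem: graded}
Suppose that $A$ satisfies no polynomial identity and has a $\mathbb Z$-grading whose support generates $\mathbb Z$. Then its graded quotient ring is $K[z^{\pm1};\sigma]$, where $K$ is the function field of a smooth projective curve and $\sigma$ has infinite order. Moreover, elements of $A_0$ have no poles on infinite orbits.
\end{lem}
\begin{proof}
The graded quotient ring is $K[z^{\pm1};\sigma]$ for some division algebra $K$. The powers of $z$ are left independent over $K$, so $K$ is a field of transcendence degree at most one by Theorem \ref{thm: bell}. Since $A$ satisfies no polynomial identity, $\sigma$ has infinite order. In particular, $K\ne k$.

To see that $K$ is finitely generated, let $W\subseteq K$ be spanned by $1$ and the coefficients of finitely many homogeneous generators of $A$. There is a nonzero homogeneous $w\in A$, of degree $e\ne0$, with $Ww\subseteq A$. Then
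$$(Ww)^n=W\sigma^e(W)\cdots\sigma^{(n-1)e}(W)\,w^n.$$
If $\sigma^{ne}(W)$ is not contained in the field generated by $W,\dots,\sigma^{(n-1)e}(W)$, then $\dim(Ww)^{n+1}\ge2\dim(Ww)^n$. This cannot happen for every $n$, so one of these fields is mapped into itself by $\sigma^e$. The same argument applies to $\sigma^{-e}$, since the corresponding products have the same dimensions. Hence the spaces $\sigma^{ie}(W)$, for $i\in\mathbb Z$, generate a finitely generated field. So do the spaces $\sigma^i(W)$, and the field they generate is $K$.

Finally, suppose that $f\in A_0$ has a pole $p$ on an infinite orbit. We may choose $p$ so that $\tau^{ie}p$ is not a pole of $f$ for any $i>0$. Put $f_j=w^jfw^{-j}=\sigma^{je}(f)$. Then $f_j$ has a pole at $\tau^{je}p$, while $f_i$ has none there for $i<j$. So the elements $f_j^\beta$ with $j,\beta\ge1$ are linearly independent. Therefore the $n^3$ words
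$$w^jf^\beta w^{l-j}=f_j^\beta w^l\qquad(1\le j,\beta\le n<l\le2n)$$
are linearly independent. They have length at most $3n$ in $f$ and $w$, which contradicts the bound on the GK dimension.
\end{proof}

\begin{prop}\label{prop: graded}
In the situation of Lemma \ref{lem: graded}, we have $A\subseteq B\subseteq Q(A)$, where $B$ is one of the algebras listed in Theorem \ref{thm: class}. In case {\rm(3)}, $A$ is connected graded.
\end{prop}
\begin{proof}
Write $A=\bigoplus A_nz^n$ with $A_n\subseteq K$. The support of $A$ is a submonoid that generates $\mathbb Z$. After reversing the grading if necessary, it is either equal to $\mathbb Z$ or contained in $\mathbb N$. Since $\sigma$ has infinite order, the curve has genus $0$ or $1$.

Suppose first that the curve $E$ has genus $1$. Then $\tau$ is a translation with no finite orbits, so $A_0=k$ by Lemma \ref{lem: graded}. If the support were $\mathbb Z$, then $A_n\sigma^n(A_{-n})\subseteq k$ would force $\dim A_n=1$ for all $n$, and hence $K=k$. So $A$ is connected graded. Let $D$ be a nonzero effective divisor bounding the poles of the coefficients of finitely many homogeneous generators. Then $A$ lies in the twisted homogeneous coordinate ring
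$$\bigoplus_{n\ge0}H^0(E,\,D+\tau D+\dots+\tau^{n-1}D)\,z^n.$$

Now suppose that the genus is $0$, and use the notation $R$ and $p_i$ of \S2. By Lemma \ref{lem: graded}, $A_0\subseteq R$. We claim that $A\subseteq R[w^{\pm1};\sigma]$ for some $w\in K^*z$. This suffices: the latter ring is a quantum torus if $\sigma(u)=qu$, and is $\mathcal D(\mathbb A^1\setminus\{0\})$ if $\sigma(u)=u+1$, with $u=-w\,d/dw$.

If the support lies in $\mathbb N$, take $w=h^{-1}z$, where $0\ne h\in R$ clears the denominators of the coefficients of finitely many homogeneous generators.

If the support is $\mathbb Z$, then on each infinite orbit we put $\pi(i)=v_{p_i}(A_i)$. This is finite because $A_i\sigma^i(A_{-i})\subseteq R$. From $A_n\sigma^n(A_{i-n})\subseteq A_i$ we obtain
\begin{equation}\label{eq: potential}
v_{p_i}(f)\ge\pi(i)-\pi(i-n)\qquad(f\in A_n).
\end{equation}
Fix nonzero $f_+\in A_1$ and $f_-\in A_{-1}$. Then \eqref{eq: potential} gives
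$$-v_{p_{i-1}}(f_-)\le\pi(i)-\pi(i-1)\le v_{p_i}(f_+).$$
So, over all the infinite orbits together, only finitely many of these differences are nonzero. Hence there is $h\in K^*$ with $v_{p_i}(h)=\pi(i)-\pi(i-1)$ at every point of every infinite orbit. Put $w=hz$. For every $n\in\mathbb Z$ we have $w^n=h_nz^n$ with $v_{p_i}(h_n)=\pi(i)-\pi(i-n)$. By \eqref{eq: potential}, $A_nz^n\subseteq Rw^n$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: class}]
If $\delta$ is locally nilpotent, then Proposition \ref{prop: lnd} and Theorem \ref{thm: noeth} give the last assertion of the theorem.

Suppose that $\delta$ is not locally nilpotent and that $A$ satisfies no polynomial identity. The generalized eigenspaces of $\delta$ grade $A$ by the subgroup of $k$ generated by the eigenvalues. This group is nonzero, finitely generated and torsion-free, so it maps onto $\mathbb Z$. Thus $A$ has a $\mathbb Z$-grading whose support generates $\mathbb Z$, and Proposition \ref{prop: graded} provides the algebra $B$.

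In cases (1) and (2), $A$ is noetherian and finitely presented by Theorem \ref{thm: noeth}. In case (3), every subalgebra of $B$ is noetherian by \cite[Theorem 1.1]{RSS}. Then $A$ is connected graded and noetherian, so it is finitely presented.

It remains to consider growth. In case (1), a product of $n$ generators has order $O(n)$, and its coefficients have poles of order $O(n)$ on a fixed finite set. In case (2), its exponents lie in $n\Delta$. In case (3), $\dim B_n=O(n)$. So $\dim V^n=O(n^2)$ in every case. By Bergman's gap theorem \cite[Chapter 2]{KL}, either $\dim V^n\ge n^2/2$ for all $n$, or $\dim V^n=O(n)$. The second possibility would force a polynomial identity \cite{SSW}, so $A$ has quadratic growth.
\end{proof}

\section{Concluding remarks and questions}
Theorem \ref{thm: noeth} holds for the Weyl algebra over any field of characteristic $0$, since its conclusions descend from the algebraic closure. Theorem \ref{thm: class} also applies when $A$ has an automorphism of infinite order that preserves a finite-dimensional generating subspace. Indeed, the Zariski closure of the group it generates has positive dimension, and its Lie algebra acts on $A$ by locally finite derivations.

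The following examples mark the limits of our results. Each is a variation on the familiar idealizer construction.

\begin{exam}
\emph{The bound on the GK dimension is sharp.} Let $I=k+xA_1$, and let $A=I+sA_1[s]$ with $s$ central. Since $[x\partial^2,x\partial^n]=(2-n)x\partial^{n+1}$, the algebra $I$ is generated by the $x\partial^n$ with $0\le n\le3$. As $A_1=I+\partial I$, the algebra $A$ is generated by $I$, $s$ and $s\partial$. It is a domain of GK dimension $3$ that satisfies no polynomial identity, and $[x,\,\cdot\,]$ is a nonzero locally nilpotent derivation.

For every subspace $U$ with $xA_1\subseteq U\subseteq A_1$, the space $sU+s^2A_1[s]$ is a left ideal of $A$. So $A$ is not left noetherian. Since $A$ embeds in the second Weyl algebra, Theorem \ref{thm: noeth} does not extend from curves to surfaces.
\end{exam}

\begin{exam}
\emph{For locally finite derivations, the polynomial identity alternative is needed.} Let $B=k[x][z;\sigma]$ with $\sigma(x)=-x$, and let $A=k+(x-1)B$. This is a domain of GK dimension $2$, and the grading by powers of $z$ gives a nonzero locally finite derivation. Its homogeneous components satisfy $A_n=A_1A_{n-1}+A_2A_{n-2}$ for $n\ge3$, so $A$ is finitely generated.

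Modulo the ideal $(x^2-1)B$, the elements $(x-1)z^n$ with $n$ odd are linearly independent and are killed on the right by $(x-1)B$. So $A$ is not right noetherian.
\end{exam}

\begin{exam}
\emph{Theorem \ref{thm: class} fails over $\mathbb R$.} Let $\mathbb H$ be the quaternions, and let $g=x^2+1$. Put $B=\mathbb H[x][y;g\,d/dx]$ and $A=\mathbb R[x]+(x-i)B$. The right ideal $\mathfrak m=(x-i)\mathbb H[x]$ satisfies $\mathfrak m^2=\mathfrak m$, because $[x-i,j]$ is a unit. By induction on the degree in $y$, the algebra $A$ is generated by $x$, $\mathfrak m$ and $\mathfrak my$, and so it is finitely generated. It is a domain of quadratic growth, and $[x,\,\cdot\,]$ is a nonzero locally nilpotent derivation. It satisfies no polynomial identity, since $Q(A)=Q(B)$ contains a Weyl algebra.

Now $gB$ is an ideal of $A$, and $(x-i)j(x-i)=gj$. Hence the elements $(x-i)jy^n$ generate an infinite direct sum of nonzero right ideals of $A/gB$. So $A$ is not right noetherian.
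\end{exam}

The hypothesis that we have not been able to remove from Theorem \ref{thm: class} is the existence of the derivation.

\begin{quest}
Let $A$ be a finitely generated $k$-algebra that is a domain of GK dimension less than three and satisfies no polynomial identity. Is $A$ noetherian?
\end{quest}

We do not know the answer even when $A$ is a subalgebra of $Q(\mathcal D(X))$. Our proof of Proposition \ref{prop: diff} uses the inclusion $A\subseteq K[\partial]$, both for the convexity in \eqref{eq: key} and to show that the elements of weight zero are scalars.

\begin{thebibliography}{99}
\bibitem{Ar} M. Artin, Some problems on three-dimensional graded domains, in \emph{Representation theory and algebraic geometry}, London Math. Soc. Lecture Note Ser. 238, Cambridge Univ. Press, 1997, 1--19.
\bibitem{AS} M. Artin and J. T. Stafford, Noncommutative graded domains with quadratic growth, \emph{Invent. Math.} 122 (1995), 231--276.
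\bibitem{Ba} V. Bavula, Solutions to two questions about the Weyl algebras, \emph{Proc. Amer. Math. Soc.} 133 (2005), 1587--1591.
\bibitem{Be1} J. P. Bell, Division algebras of Gelfand-Kirillov transcendence degree 2, \emph{Israel J. Math.} 171 (2009); arXiv:math/0702119.
\bibitem{Be2} J. P. Bell, Simple algebras of Gelfand-Kirillov dimension two, \emph{Proc. Amer. Math. Soc.} 137 (2009), 877--883.
\bibitem{BR} J. P. Bell and D. Rogalski, $\mathbb Z$-graded simple rings, \emph{Trans. Amer. Math. Soc.} 368 (2016); arXiv:1310.5406.
\bibitem{BS} J. P. Bell and A. Smoktunowicz, Rings of differential operators on curves, \emph{Israel J. Math.} 192 (2012); arXiv:1101.1123.
\bibitem{KL} G. R. Krause and T. H. Lenagan, \emph{Growth of algebras and Gelfand-Kirillov dimension}, revised edition, Amer. Math. Soc., 2000.
\bibitem{PS} M. van der Put and M. F. Singer, \emph{Galois theory of linear differential equations}, Springer, 2003.
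\bibitem{RSS} D. Rogalski, S. J. Sierra and J. T. Stafford, Algebras in which every subalgebra is noetherian, \emph{Proc. Amer. Math. Soc.} 142 (2014); arXiv:1112.3869.
\bibitem{SSW} L. W. Small, J. T. Stafford and R. B. Warfield, Jr., Affine algebras of Gelfand-Kirillov dimension one are PI, \emph{Math. Proc. Cambridge Philos. Soc.} 97 (1985), 407--414.
\bibitem{SS} S. P. Smith and J. T. Stafford, Differential operators on an affine curve, \emph{Proc. London Math. Soc.} 56 (1988), 229--259.
\end{thebibliography}
\end{document}
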